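\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\Nm}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ex}{ex}

\title{From approximate to exact distances:\\ the bound $(1+\sqrt2)^n$ for colouring space\\ and the sharp Frankl--R\"odl exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a measurable subset of $\R^n$ with no two points at distance $1$ has density at most $(\sqrt2-1+o(1))^n$. With a theorem of Davies this gives $\chi(\R^n)\ge(2.414\ldots-o(1))^n$. The best previous base was $2$, and the best upper bound has base $2.598\ldots$. We also determine, up to a factor $e^{o(n)}$, the largest family of subsets of $[n]$ with one forbidden intersection size, proving a conjecture of Mubayi and R\"odl. Both results come from one principle: if the inner product of two independent, sufficiently spread random vectors is typically close to $t$, then it is sometimes exactly $t$.
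\end{abstract}

\section{Introduction}

Logarithms are natural, and $H(x)=-x\log x-(1-x)\log(1-x)$.

\subsection*{The chromatic number of space}

Let $\chi(\R^n)$ be the least number of colours needed to colour $\R^n$ so that points at distance $1$ get different colours. Let $m_1(\R^n)$ be the supremum of the upper densities of measurable sets with no two points at distance $1$.

Frankl and Wilson \cite{FW} proved that $\chi(\R^n)$ grows exponentially. For many years the best bases were $1.239$ from below (Raigorodskii \cite{Rai}) and $3$ from above (Larman and Rogers \cite{LR}). Bachoc, Passuello and Thiery \cite{BPT} proved $m_1(\R^n)\le(1.268+o(1))^{-n}$. The current bounds are
\[
(2+o(1))^n\le 1/m_1(\R^n)\le\chi(\R^n)\le\big(3\sqrt3/2+o(1)\big)^n .
\]
The first two inequalities are due to Davies \cite{Dav}. The last is due to Hoffman, with a simple proof by Davies; see \cite{Dav2}. Davies conjectured that one of the bases $2$ and $3\sqrt3/2=2.598\ldots$ is the truth. We rule out the first and close more than two thirds of the gap.

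\begin{thm}\label{space}
$m_1(\R^n)\le(\sqrt2-1+o(1))^n$. Consequently $\chi(\R^n)\ge(1+\sqrt2-o(1))^n$.
\end{thm}

The density bound immediately gives the bound for measurable colourings. For arbitrary colourings we use \cite[Theorem 1.1]{Dav}: for $n\ge5$, both $\chi(\R^n)$ and $\chi(\mathbb Q^n)$ equal the measurable chromatic number of $\R^n$. This is the only use we make of a recent result.

\subsection*{Forbidden intersections}

Let $\ex(n,t)$ be the largest size of a family of subsets of $[n]$ in which no two sets meet in exactly $t$ elements. Solving a problem of Erd\H os, Frankl and R\"odl \cite{FR} showed that $\ex(n,t)$ is exponentially smaller than $2^n$ for $\eps n<t<(1/2-\eps)n$. For example, $\ex(n,\lfloor n/4\rfloor)\le1.99^n$. Frankl and F\"uredi \cite{FF} found $\ex(n,t)$ for fixed $t$ and large $n$.

Mubayi and R\"odl \cite{MR} conjectured that for linear $t$ it is optimal, up to a factor $e^{o(n)}$, to take all sets of size less than $t$ or greater than $(n+t)/2$. They proved the corresponding bound when $\eps n<t<n/5$ and a whole interval of $n^{0.525}$ sizes is forbidden. The interval supplies a prime to which the Frankl--Wilson theorem applies. Keevash and Long \cite{KL} deduced the Frankl--R\"odl theorem from the Frankl--Wilson theorem, with a loss in the exponent, and closed their paper with this conjecture. We prove it.

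\begin{thm}\label{MRthm}
Uniformly for $0\le t\le n/2$, with $\tau=t/n$,
\[
\log\ex(n,t)=nH\big(\max\{\tau,(1-\tau)/2\}\big)+o(n).
\]
In particular $\ex(n,\lfloor n/4\rfloor)=(1.9378\ldots+o(1))^n$.
\end{thm}

We deduce this from a sharp theorem on codes.

\begin{thm}\label{codes}
Uniformly for even $d$ with $(\sqrt2-1)n\le d\le n$, the largest subset of $\{0,1\}^n$ with no two words at Hamming distance $d$ has size $\exp(nH(d/2n)+o(n))$.
\end{thm}

The case $d=n/2$ shows that the orthogonality graph on $\{\pm1\}^n$ has independence number $(4\cdot3^{-3/4}+o(1))^n$ for all $n$ divisible by $4$. This was known when $n/4$ is a prime power \cite{FW,Fr}. Exact results for $d$ within about $\sqrt n$ of $n$ appear in \cite{JY}.

\subsection*{The exactness principle}

Let $X\sim\mu$ and $Y\sim\nu$ be independent random vectors. Given a scale $n$, a constant $c>0$ and a set $\Theta\subset\R$, call $(\mu,\nu)$ \emph{$c$-smooth on $\Theta$} if
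\begin{equation}\label{smooth}
\big|\E f(X)g(Y)e^{i\theta\ip XY}\big|\le(1+\theta^2)^{-cn}\qquad(\theta\in\Theta)
\end{equation}
for all complex Borel functions with $|f|,|g|\le e^{cn}$ and $\E|f(X)|,\E|g(Y)|\le1$.

\begin{thm}\label{exact}
For all $C\ge1$ and $c>0$ there is $\gamma>0$ such that the following holds for large $n$. Let $N\le Cn$, let $\mu,\nu$ be probability measures on $\{x\in\R^N:|x|\le C\sqrt n\}$, and let $t\in\R$. Suppose that $(\mu,\nu)$ is $c$-smooth on $\Theta$, where either $\Theta=\R$, or $\Theta=[-\pi,\pi]$ and $\ip XY-t$ is integer-valued. If
\[
\E|\ip XY-t|\le\gamma n,
\]
then $\ip xy=t$ for some $x\in\supp\mu$ and $y\in\supp\nu$.
\end{thm}

The hypothesis is mild. In Euclidean space it holds for sets of any exponentially small density.

To see where $1+\sqrt2$ comes from, suppose a set consists of pieces of diameter less than $1$, at mutual distances greater than $1$. Passing to the $s$-neighbourhood multiplies the volume of each piece by at least $(1+2s)^n$. For $s<1/\sqrt2$ these neighbourhoods have bounded overlap, as in Blichfeldt's bound for sphere packings \cite{Bl}. A general set has no such pieces. However, Theorem~\ref{exact} turns one forbidden distance into a forbidden interval of \emph{mean} squared distances between suitable measures on the set. A slowly moving measure cannot cross this interval, and that produces the pieces.

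\subsection*{Tools and credits}

We use the following classical results. Here $B(z,r)$ is a closed ball, $B_r=B(0,r)$, $\Nm$ is the standard normal distribution function, $1<p\le2$ and $1/p+1/p'=1$.
\begin{itemize}
\item[(T1)] The sharp Hausdorff--Young inequality \cite{Be}: if $\hat F(\xi)=\int_{\R^n}F(x)e^{-2\pi i\ip x\xi}dx$, then $\|\hat F\|_{p'}\le(p^{1/p}/p'^{1/p'})^{n/2}\|F\|_p$.
\item[(T2)] Beckner's inequality on $\{\pm1\}^m$ with the uniform probability measure \cite{Be}: if $\omega=\pm i\sqrt{p-1}$ and $T_\omega f(\eta)=\E_\xi f(\xi)\prod_j(1+\omega\xi_j\eta_j)$, then $\|T_\omega f\|_{p'}\le\|f\|_p$ for complex $f$.
\item[(T3)] By the Brunn--Minkowski and isodiametric inequalities, a compact set $\Omega\subset\R^n$ of diameter at most $2a$ satisfies $\vol(\Omega+B_\rho)\ge(1+\rho/a)^n\vol\Omega$.
\item[(T4)] Gaussian isoperimetry: the $\rho$-neighbourhood of a set of standard Gaussian measure $\Nm(x)$ has measure at least $\Nm(x+\rho)$. We also use the Poincar\'e inequality $\Var f(G)\le\E|\nabla f(G)|^2$ for a standard Gaussian vector $G$.
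\item[(T5)] Kleitman's theorem \cite{Kl}: a subset of $\{0,1\}^n$ of Hamming diameter at most $2j<n$ has size at most $\sum_{i\le j}\binom ni$.
\end{itemize}

Several ideas have antecedents. Rao and Yehudayoff \cite{RY} proved anticoncentration and smoothness for inner products on large subsets of the cube. Regularising by a penalised optimisation is in the spirit of spread approximation \cite{KZ}. The differential equation in Lemma~\ref{clt} is the Stein--Tikhomirov method. Lemma~\ref{pin} is a variant of the pinning lemma \cite{Mo,RT}. Section~\ref{sec:codes} uses the Knothe--Rosenblatt coupling, as in Marton's approach to concentration \cite{Ma}.

For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm. We write $D(\cdot\|\cdot)$ for relative entropy and $\mathcal I(\cdot\,;\cdot)$ for mutual information.

\section{Proof of the exactness principle}

We first prove a central limit theorem for inner products. We then reweight $\mu$ and $\nu$ so that it applies, with $t$ lying in the bulk of the distribution.

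\begin{lem}\label{clt}
Fix $K\ge1$. For a sequence of values $n\to\infty$, let $X,Y$ be independent centred random vectors in $\R^N$, where $N\le Kn$ and $|X|,|Y|\le K\sqrt n$. Let $\Sigma_X,\Sigma_Y$ be their covariance matrices. Suppose that
\begin{itemize}
\item[(i)] $\E\big|\E[X\mid Z]\big|^2\le K\,\mathcal I(X;Z)$ for every random vector $Z$ coupled with $X$;
\item[(ii)] for $W\in\{X,Y\}$ we have $\|\Sigma_W\|\le K$, and
$\|\E f(W)(WW^T-\Sigma_W)\|_F\le K\|f(W)\|_2$ for all bounded complex $f$.
\end{itemize}
Put $T=\ip XY/\sqrt n$ and $\sigma^2=\E T^2=\tr(\Sigma_X\Sigma_Y)/n$. Then for each fixed $u\in\R$, uniformly over complex functions with $|p|,|q|\le1$,
\[
\E\,p(X)q(Y)e^{iuT}=\E p(X)\,\E q(Y)\,e^{-\sigma^2u^2/2}+o(1).
\]
\end{lem}

\begin{proof}
By linearity assume $0\le p\le1$. All estimates will be uniform for $u$ in a bounded interval. By duality, (ii) gives
\begin{equation}\label{dual}
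|\E f(Y)Y|\le\sqrt K\|f(Y)\|_2,\qquad \Var(W^TMW)\le K^2\|M\|_F^2
\end{equation}
for every real matrix $M$. Write $\Sigma=\Sigma_Y$, and for $h\in\R^N$ define
\[
\Phi(h)=\E\,q(Y)e^{i\ip hY},\qquad V(h)=\E\,q(Y)e^{i\ip hY}Y,\qquad U(h)=V(h)-i\Phi(h)\Sigma h .
\]
Thus $|\Phi|\le1$ and $|V|\le\sqrt K$.

\emph{Step 1: $U(h)$ can be recovered from a very noisy copy of $h$.} Fix $\lambda\ge1$. Let $G$ be an independent standard Gaussian vector in $\R^N$, and put $g=\lambda G/\sqrt n$ and $b=\exp(-\lambda^2\tr\Sigma/2n)$. Note that $b^{-1}=O_\lambda(1)$. We claim that, for $|h|=O(1)$,
\begin{equation}\label{recover}
\E_g|U(h+g)-bU(h)|^2=O_\lambda(1/n).
\end{equation}
The Jacobian matrix of $U$ at any point $h$ is
\[
i\,\E\big[q(Y)e^{i\ip hY}(YY^T-\Sigma)\big]+\Sigma h\,V(h)^T,
\]
which has Frobenius norm $O(1+|h|)$ by (ii). The Poincar\'e inequality, summed over coordinates, gives $\E_g|U(h+g)-\E_gU(h+g)|^2=O_\lambda(1/n)$.

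For the mean, put $\omega=e^{-\lambda^2|Y|^2/2n}$. Since $\E_ge^{i\ip gY}=\omega$ and $\E_g\,ge^{i\ip gY}=i\lambda^2\omega Y/n$,
\[
\E_gU(h+g)-bU(h)=\E\Big[q(Y)e^{i\ip hY}\Big((\omega-b)(Y-i\Sigma h)+\frac{\lambda^2}n\,\omega\,\Sigma Y\Big)\Big].
\]
By \eqref{dual}, $\Var|Y|^2=O(n)$, so $\|\omega-b\|_2=O_\lambda(n^{-1/2})$. By the first inequality in \eqref{dual}, the displayed vector has norm $O_\lambda(n^{-1/2})$. This proves \eqref{recover}.

\emph{Step 2: $U$ is almost uncorrelated with $X$.} From now on $h=uX/\sqrt n$. Put $Z=uX+\lambda G$ and $\hat U=b^{-1}U(Z/\sqrt n)$. By \eqref{recover}, $\|\hat U-U(h)\|_2=O_\lambda(n^{-1/2})$. In particular $\|\hat U\|_2=O(1)$ for large $n$, with a constant independent of $\lambda$.

Let $\xi\in\{0,1\}$ satisfy $\P(\xi=1\mid X,G)=p(X)$. Then
\[
\mathcal I(X;Z,\xi)\le \frac{u^2\E|X|^2}{2\lambda^2}+\log2 .
\]
Write $\cdot$ for the bilinear dot product. Since $\hat U$ is a function of $Z$, Cauchy--Schwarz and (i) give
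\[
|\E\,p(X)X\cdot\hat U|=\big|\E\big[\xi\,\E[X\mid Z,\xi]\cdot\hat U\big]\big|=O(1+\sqrt n/\lambda).
\]
Replacing $\hat U$ by $U(h)$ costs $O_\lambda(1)$. As $\lambda$ is arbitrary, $\E\,p(X)X\cdot U(h)=o(\sqrt n)$.

\emph{Step 3.} Let $F(u)=\E\,p(X)q(Y)e^{iuT}=\E\,p(X)\Phi(h)$. Then
\[
F'(u)=\frac i{\sqrt n}\E\,p(X)X\cdot V(h)=\frac i{\sqrt n}\E\,p(X)X\cdot U(h)-u\,\E\Big[p(X)\Phi(h)\frac{X^T\Sigma X}n\Big].
\]
The variable $X^T\Sigma X/n$ has mean $\sigma^2=O(1)$, and its variance is $O(1/n)$ by \eqref{dual}. Hence $F'(u)=-\sigma^2uF(u)+o(1)$. So $e^{\sigma^2u^2/2}F(u)$ has derivative $o(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Suppose there is a sequence of counterexamples with $n\to\infty$ and $\E_{\mu\times\nu}|\ip XY-t|=o(n)$. Choose $\Lambda\to\infty$ so slowly that $\Lambda\,\E_{\mu\times\nu}|\ip XY-t|=o(n)$, and put $\eta=c/(17C^2)$.

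For a probability measure $\alpha$ on the ball, with mean $m_\alpha$ and covariance $\Sigma_\alpha$, let
\[
\Psi(\alpha)=|m_\alpha|^2-\log\det(I+\Sigma_\alpha).
\]
Since $0\le\log\det(I+\Sigma_\alpha)\le\tr\Sigma_\alpha$, we have $|\Psi|\le C^2n$. Choose $(\alpha,\beta)$ to minimise
\[
J(\alpha,\beta)=D(\alpha\|\mu)+D(\beta\|\nu)-\eta\Psi(\alpha)-\eta\Psi(\beta)+\Lambda\,\E_{\alpha\times\beta}|\ip XY-t| .
\]
A minimiser exists because $J$ is lower semicontinuous on a weakly compact set. From now on $X\sim\alpha$ and $Y\sim\beta$ are independent, and
\[
S=\ip XY-t,\qquad \bar X=X-m_\alpha,\qquad \bar Y=Y-m_\beta .
\]
Comparison with $J(\mu,\nu)$ gives
\begin{equation}\label{budget}
D(\alpha\|\mu)+D(\beta\|\nu)+\Lambda\,\E|S|\le4\eta C^2n+o(n).
\end{equation}

\emph{First variation.} Put $M=(I+\Sigma_\alpha)^{-1}$ and
$\psi(x)=2\ip{m_\alpha}x-(x-m_\alpha)^TM(x-m_\alpha)$, so $|\psi|\le6C^2n$. Let $\alpha'$ be any probability measure on the ball. Concavity of $\log\det$ gives
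\[
\log\det(I+\Sigma_{\alpha'})-\log\det(I+\Sigma_\alpha)\le\tr M(\Sigma_{\alpha'}-\Sigma_\alpha)\le\int(x-m_\alpha)^TM(x-m_\alpha)\,d(\alpha'-\alpha).
\]
Therefore $\Psi(\alpha')-\Psi(\alpha)\ge|m_{\alpha'}-m_\alpha|^2+\int\psi\,d(\alpha'-\alpha)$.

Let $w(x)=\eta\psi(x)-\Lambda\,\E|\ip xY-t|$, and let $\mu_w$ be the probability measure proportional to $e^w\mu$. The inequality $J(\alpha',\beta)\ge J(\alpha,\beta)$ now implies
\[
D(\alpha'\|\mu_w)\ge D(\alpha\|\mu_w)+\eta|m_{\alpha'}-m_\alpha|^2 .
\]
Taking $\alpha'=\mu_w$ shows that $\alpha=\mu_w$. This has two consequences.

First, $\eta|m_{\alpha'}-m_\alpha|^2\le D(\alpha'\|\alpha)$ for all $\alpha'$. Applying this to the conditional laws of $X$ given $Z$ and averaging gives hypothesis (i) of Lemma~\ref{clt} for $\bar X$.

Second, by \eqref{budget}, for large $n$,
\begin{equation}\label{dens}
\log\frac{d\alpha}{d\mu}=w-\int w\,d\alpha+D(\alpha\|\mu)\le12\eta C^2n+\Lambda\,\E|S|+D(\alpha\|\mu)\le cn .
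\end{equation}
The same holds for $\beta$.

\emph{Second variation.} Let $f$ be real and bounded with $\E f(X)=0$. Put $v=\E f(X)\bar X$ and $B=\E f(X)\bar X\bar X^T$. For small $s$, the probability measure $\alpha_s=(1+sf)\alpha$ has mean $m_\alpha+sv$ and covariance $\Sigma_\alpha+sB-s^2vv^T$. At $s=0$,
\[
\frac{d^2}{ds^2}D(\alpha_s\|\mu)=\E f(X)^2,\qquad
\frac{d^2}{ds^2}\Psi(\alpha_s)=2|v|^2+2v^TMv+\|M^{1/2}BM^{1/2}\|_F^2\ge0 .
\]
The last term of $J$ is linear in $\alpha$, so minimality gives
\[
2|v|^2+\|M^{1/2}BM^{1/2}\|_F^2\le\eta^{-1}\E f(X)^2 .
\]
Taking $f(X)=\ip e{\bar X}$, with $e$ a top eigenvector of $\Sigma_\alpha$, gives $\|\Sigma_\alpha\|\le1/(2\eta)$. For general $f$ we then get $\|B\|_F\le(1+1/(2\eta))\eta^{-1/2}\|f(X)\|_2$. Subtracting means and separating real and imaginary parts gives hypothesis (ii) for $\bar X$, and likewise for $\bar Y$. Thus Lemma~\ref{clt} applies to $\bar X,\bar Y$.

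Next vary both measures at once, to $(1+sf)\alpha$ and $(1\pm sg)\beta$, where $g$ is real and bounded with $\E g(Y)=0$. The second derivatives of $\Psi$ are nonnegative, so minimality gives
\[
2\Lambda\,\big|\E f(X)g(Y)|S|\big|\le\E f(X)^2+\E g(Y)^2 .
\]
Take $f(X)=\bar X_j$ and $g(Y)=\bar Y_j$, and sum over $j$:
\begin{equation}\label{mixed}
\big|\E\ip{\bar X}{\bar Y}|S|\big|\le C^2n/\Lambda=o(n).
\end{equation}

\emph{The target lies in the bulk.} Write $W=S/\sqrt n=a+L+T$, where
\[
a=\E W,\qquad L=\frac{\ip{\bar X}{m_\beta}+\ip{m_\alpha}{\bar Y}}{\sqrt n},\qquad T=\frac{\ip{\bar X}{\bar Y}}{\sqrt n}.
\]
Both $\E L^2$ and $\E T^2$ are bounded, and $\E T=\E TL=0$. Pass to a subsequence with $\E T^2\to\sigma_0^2$. By Lemma~\ref{clt}, $T$ converges in law to a centred Gaussian of variance $\sigma_0^2$. As the second moments also converge, $T^2$ is uniformly integrable.

By \eqref{dens}, we may apply \eqref{smooth} to $d\alpha/d\mu$ and $d\beta/d\nu$, multiplied by any functions of modulus one. For $u\in\sqrt n\,\Theta$ and large $n$ this gives
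\begin{equation}\label{dom}
|\E e^{iuT}|,\ |\E e^{iuW}|\le(1+u^2/n)^{-cn}\le(1+cu^2)^{-1}.
\end{equation}
In particular $\sigma_0>0$.

Suppose $|a|\to\infty$ along a subsequence. We have
\[
\big||W|-\sgn(a)W\big|\le2|L+T|\,\mathbf 1_{\{|L+T|>|a|\}},
\]
and the event on the right has probability $o(1)$. By Cauchy--Schwarz and uniform integrability of $T^2$,
\[
\E\,T|W|=\sgn(a)\,\E TW+o(1)=\sgn(a)\,\sigma_0^2+o(1).
\]
This contradicts \eqref{mixed}. So $a$ is bounded.

\emph{Conclusion.} Pass to a subsequence along which $a+L$ converges in law to some $L_\infty$. Since $e^{iuL}$ has the form $p(X)q(Y)$, Lemma~\ref{clt} gives $\E e^{iuW}\to\E e^{iuL_\infty}e^{-\sigma_0^2u^2/2}$. By \eqref{dom} and dominated convergence,
\[
\frac1{2\pi}\int_{\sqrt n\,\Theta}\E e^{iuW}du\ \longrightarrow\ \frac1{\sqrt{2\pi}\,\sigma_0}\,\E e^{-L_\infty^2/2\sigma_0^2}>0 .
\]
In the integer case the left side equals $\sqrt n\,\P(S=0)$. If $\Theta=\R$, it is the value at $0$ of the continuous density of $W$. In either case $0$ lies in the support of $S$ for large $n$. That support is contained in the compact set $\{\ip xy-t:x\in\supp\mu,\ y\in\supp\nu\}$, a contradiction.
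\end{proof}

\section{Pinning and components}

To apply Theorem~\ref{exact} we need measures under which distances concentrate. The next lemma supplies them at a cost independent of the dimension. For a partition $\cP$, write $\cP(x)$ for the part containing $x$.

\begin{lem}\label{pin}
For every $\eps>0$ there is $k$ with the following property. Let $\xi$ be a random unit vector in any dimension, coupled with a random vector $Z$. Then there is a Borel partition $\cP$ of the sphere into at most $k$ parts such that
\[
\P\big(\|\Cov(\xi\mid Z,\cP(\xi))\|>\eps\big)\le\eps .
\]
\end{lem}

\begin{proof}
Start with the trivial partition. Given $\cP$, let $\mathcal F$ be generated by $Z$ and $\cP(\xi)$, and put $m=\E[\xi\mid\mathcal F]$ and $\Sigma=\Cov(\xi\mid\mathcal F)$. For a vector $g$, refine $\cP$ by $\sgn\ip g\xi\in\{\pm1\}$, and let $m_g$ be the new conditional mean. Put
\[
v(g)=\E[(\xi-m)\sgn\ip g\xi\mid\mathcal F]=\E[(m_g-m)\sgn\ip g\xi\mid\mathcal F].
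\]
Then $\E|m_g|^2-\E|m|^2=\E|m_g-m|^2\ge\E|v(g)|^2$.

For standard Gaussian $g$ we have $\E_g\,g\sgn\ip g\xi=\sqrt{2/\pi}\,\xi$, so $\E_g\,v(g)g^T=\sqrt{2/\pi}\,\Sigma$. Bessel's inequality gives $\E_g|v(g)|^2\ge\frac2\pi\|\Sigma\|_F^2$. If $\cP$ fails the conclusion, some $g$ therefore increases $\E|m|^2$ by at least $2\eps^3/\pi$. Since $|m|\le1$, the process stops after at most $\pi/(2\eps^3)$ refinements.
\end{proof}

We record three elementary facts. First, if $X,Y$ are independent, lie in the unit ball, and have covariances of norm at most $\eps$, then conditioning on $Y$ shows that
\begin{equation}\label{conc}
\Var\ip XY\le2\eps .
\end{equation}
Second, total variation distance satisfies
\begin{equation}\label{tv}
d_{TV}\big(\mu(\cdot\mid P),\mu'(\cdot\mid P)\big)\le2d_{TV}(\mu,\mu')/\mu(P).
\end{equation}
Third, define the \emph{$\rho$-components} of $\Omega\subset\R^n$ to be the components of the graph on $\Omega$ that joins points at distance at most $2\rho$. There are countably many, they are relatively open and closed in $\Omega$, and their $\rho$-neighbourhoods are disjoint.

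\section{Euclidean space: proof of Theorem~\ref{space}}

\begin{lem}\label{gap}
For all $R,L\ge1$ there is $\gamma\in(0,1)$ such that the following holds for large $n$. Let $X,Y$ be independent random points of $B_R\subset\R^n$ with densities at most $L^n/\vol B_1$. If $\E\big||X-Y|^2-1\big|\le\gamma$, then $|x-y|=1$ for some $x\in\supp X$ and $y\in\supp Y$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{exact}, with $t=-n/2$, to the vectors
\[
\sqrt n\,(X,-|X|^2/2,1),\qquad\sqrt n\,(Y,1,-|Y|^2/2)
\]
in $\R^{n+2}$. Their inner product is $-n|X-Y|^2/2$. It remains to check smoothness on $\R$ for some $c=c(L)\le1$.

Since $\vol B_{\sqrt n}\ge1$, the densities of $\sqrt nX$ and $\sqrt nY$ are at most $L^n$. The extra coordinates only contribute factors of modulus one to $f$ and $g$. So it suffices to bound
\[
A(\theta)=\Big|\iint F(x)G(y)e^{i\theta\ip xy}\,dx\,dy\Big|
\]
for $\theta\ne0$, where $\|F\|_1,\|G\|_1\le1$ and $\|F\|_\infty,\|G\|_\infty\le(eL)^n$.

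Let $r=1/p'\in(0,1/2]$. Then $\|F\|_p,\|G\|_p\le(eL)^{rn}$, and $p^{1/p}/p'^{1/p'}=r^r(1-r)^{-(1-r)}\le(er)^r$. By H\"older's inequality and (T1),
\[
A(\theta)\le(2\pi/|\theta|)^{rn}(er)^{rn/2}(eL)^{2rn}=(\kappa r/\theta^2)^{rn/2},\qquad\kappa=4\pi^2e^5L^4 .
\]
Choose $r=\theta^2/(e\kappa(1+\theta^2))$ and $c=1/(2e\kappa)$. Then
\[
\log A(\theta)\le-cn\,\frac{\theta^2}{1+\theta^2}\big(1+\log(1+\theta^2)\big)\le-cn\log(1+\theta^2),
\]
because $\theta^2\ge\log(1+\theta^2)$.
\end{proof}

Fix $R\ge3$ and $0<\delta<1/4$. Let $A\subset B_R$ be compact, with no two points at distance $1$. Define
\[
v=\Big(\frac\delta{R+1}\Big)^n\vol B_1,\qquad E_s=\{z\in\R^n:\vol(A\cap B(z,s))\ge v\}.
\]
Each $E_s$ is a compact subset of $B_{R+s}$, and $E_s+B_\rho\subset E_{s+\rho}$. Integrating $\vol(A\cap B(z,\delta))$ over $z$ gives $\vol A\cdot\vol B_\delta\le\vol E_\delta\cdot\vol B_\delta+v\vol B_{R+1}$. That is,
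\begin{equation}\label{start}
\vol A\le\vol E_\delta+\vol B_1 .
\end{equation}

\begin{lem}\label{grow}
Let $\rho=n^{-3/4}$ and $r=n^{-1/8}$. There is $k=k(R,\delta)$ such that, for $n\ge n_0(R,\delta)$ and $\delta\le s\le1/\sqrt2-\delta$,
\[
\vol E_{s+\rho}\ge\frac1{2k}\Big(\frac{s+\rho+1/2+2r}{s+1/2+2r}\Big)^n\vol E_s .
\]
\end{lem}

\begin{proof}
We may assume $\vol E_s>0$. Take $\gamma$ from Lemma~\ref{gap} with $L=2(R+1)/\delta$. Put $\eps=(\gamma/(14R^2))^2<1/4$, and take $k$ from Lemma~\ref{pin}.

\emph{A slowly varying family of measures.} For $z\in E_s$, choose $w$ uniformly in $B(z,r)$, and then choose a point uniformly in $A\cap B(w,s+r)$. Let $\mu_z$ be the law of this point. It is supported in $A\cap B(z,s+2r)$. Its density is at most $1/v$, since $B(w,s+r)\supset B(z,s)$.

The volume of the unit ball of $\R^{n-1}$ is $O(\sqrt n)$ times that of the unit ball of $\R^n$. Hence
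\begin{equation}\label{slow}
d_{TV}(\mu_z,\mu_{z'})\le\frac{\vol(B(z,r)\setminus B(z',r))}{\vol B_r}=O(\sqrt n\,|z-z'|/r).
\end{equation}
This is $O(n^{-1/8})$ when $|z-z'|\le2\rho$.

\emph{Pinning.} Lift $x\in B_R$ to the unit vector $\hat x=(x/R,\sqrt{1-|x|^2/R^2})$. Call a probability measure on $B_R$ \emph{pure} if its lift has covariance of norm at most $\eps$.

Let $Z$ be uniform on $E_s$, and let $X\sim\mu_Z$. Lemma~\ref{pin} gives a partition $\cP$ of $B_R$ into at most $k$ parts such that $\mu_Z(\cdot\mid\cP(X))$ is pure with probability at least $3/4$. Also $\mu_Z(\cP(X))\ge1/(4k)$ with probability at least $3/4$. So for some part $P$, the set
\[
\Omega=\{z\in E_s:\ \mu_z(P)\ge1/(4k)\text{ and }\nu_z:=\mu_z(\cdot\mid P)\text{ is pure}\}
\]
has volume at least $\vol E_s/(2k)$. It is compact by \eqref{slow}.

\emph{The gap.} For $z,z'\in\Omega$, let $X\sim\nu_z$ and $Y\sim\nu_{z'}$ be independent, and put $Q(z,z')=\E|X-Y|^2$. Since $|X|^2=R^2(1-\hat X_{n+1}^2)$, purity shows that $|X|^2$ has standard deviation at most $2R^2\sqrt\eps$, and likewise for $|Y|^2$. With \eqref{conc}, the standard deviation of $|X-Y|^2$ is at most $(4+2\sqrt2)R^2\sqrt\eps\le\gamma/2$.

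Both laws are supported in $A$ and have density at most $4k/v\le L^n/\vol B_1$. Lemma~\ref{gap} therefore gives $\E\big||X-Y|^2-1\big|>\gamma$, and so
\begin{equation}\label{Qgap}
|Q(z,z')-1|>\gamma/2\qquad(z,z'\in\Omega).
\end{equation}

\emph{Components have small diameter.} For $z\in\Omega$ and $X\sim\nu_z$,
\[
Q(z,z)=2\E|X-\E X|^2\le2\E|X-z|^2\le2(s+2r)^2<1 .
\]
By \eqref{tv} and \eqref{slow}, moving $z'$ to another point of $\Omega$ within distance $2\rho$ changes $Q(z,z')$ by $o(1)$. By \eqref{Qgap} and induction along a path, $Q(z,z')<1$ whenever $z,z'$ lie in the same $\rho$-component. The means of $\nu_z$ and $\nu_{z'}$ are then within distance $1$, so $|z-z'|\le1+2(s+2r)$.

Apply (T3) to each component with $a=s+1/2+2r$. The $\rho$-neighbourhoods of the components are disjoint subsets of $E_{s+\rho}$, so summing proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
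Apply Lemma~\ref{grow} for $s=\delta,\delta+\rho,\delta+2\rho,\dots$, as long as $s\le1/\sqrt2-\delta$. There are $O(n^{3/4})$ steps, so the factors $1/(2k)$ contribute $e^{-o(n)}$. The other factors telescope, and the final set lies in $B_{R+1}$. Thus
\[
\vol B_{R+1}\ge\Big(\frac{1+\sqrt2-2\delta}{1+2\delta}-o(1)\Big)^n\vol E_\delta .
\]
By \eqref{start}, uniformly in $A$,
\[
\frac{\vol A}{\vol B_R}\le\Big(\frac{R+1}R\cdot\frac{1+2\delta}{1+\sqrt2-2\delta}+o(1)\Big)^n+R^{-n}.
\]
By inner regularity, this bounds the density of any measurable set avoiding distance $1$ in any ball of radius $R$. Averaging over the centre of the ball bounds its upper density. Now take $n$th roots and let $n\to\infty$. Then let $R\to\infty$ and $\delta\to0$.
\end{proof}

\section{Codes: proof of Theorem~\ref{codes}}\label{sec:codes}

For an interval $I\subset[n]$, let $I^-$ and $I^+$ be the sets of coordinates before and after $I$. We write $\mu(x_J)$ for the marginal probability of the pattern $x_J$, and $d_H$ for Hamming distance. Smoothness needs entropy on just one interval, provided we read $X$ forwards and $Y$ backwards.

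\begin{lem}\label{cubesmooth}
Let $|I|=m$, and let $\mu,\nu$ be probability measures on $\{0,1\}^n$. Suppose there are probability measures $\mu^0,\nu^0$, and numbers $M_1,M_2$ with $M_1M_2\le e^{2m/5}$, such that for all $x,y$,
\[
\mu(x_{I^-},x_I)\le M_12^{-m}\mu^0(x_{I^-}),\qquad\nu(y_{I^+},y_I)\le M_22^{-m}\nu^0(y_{I^+}).
\]
Then $(\mu,\nu)$ is $c$-smooth on $[-\pi,\pi]$ whenever $0<c\le m/(800n)$.
\end{lem}

\begin{proof}
Let $0<|\theta|\le\pi$. Put $\phi=\theta/4$, $r=\sin^2\phi$ and $p=1/(1-r)\in(1,2]$.

For bits $x,y$ with signs $\xi=2x-1$ and $\eta=2y-1$, the kernel $e^{i\theta xy}$ equals $e^{i\phi\xi\eta}=\cos\phi\,(1+i\xi\eta\tan\phi)$, up to unimodular factors that each depend on one variable. Since $|\tan\phi|=\sqrt{p-1}$, (T2) and H\"older's inequality give, for complex $F,G$ on $\{0,1\}^I$,
\begin{equation}\label{bk}
\Big|\sum_{x,y}F(x)G(y)e^{i\theta\ip xy}\Big|\le(\cos\phi)^m\|2^mF\|_p\|2^mG\|_p ,
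\end{equation}
with norms taken under the uniform probability measure.

Let $f,g$ be as in \eqref{smooth}, and fix $x_{I^-}$ and $y_{I^+}$. Their contribution to $\E f(X)g(Y)e^{i\theta\ip XY}$ is the sum in \eqref{bk} with
\[
F(x_I)=\sum_{x_{I^+}}f(x)\mu(x)e^{i\theta\ip{x_{I^+}}{y_{I^+}}},\qquad
G(y_I)=\sum_{y_{I^-}}g(y)\nu(y)e^{i\theta\ip{x_{I^-}}{y_{I^-}}}.
\]
Put $w(x_{I^-})=\sum_{x_I,x_{I^+}}|f(x)|\mu(x)$. Interpolating between the $1$-norm and the supremum norm,
\[
\|2^mF\|_p\le w(x_{I^-})^{1-r}\big(e^{cn}M_1\mu^0(x_{I^-})\big)^r .
\]
Since $\sum w\le1$, H\"older's inequality shows that the right side sums over $x_{I^-}$ to at most $(e^{cn}M_1)^r$. The same argument applies to $G$. As $\cos\phi\le e^{-r/2}$ and $r\ge\theta^2/40$, the total is at most
\[
\exp\big(-r(m/2-2cn-2m/5)\big)\le e^{-m\theta^2/800}\le(1+\theta^2)^{-cn}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{codes}]
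The words of weight less than $d/2$ give the lower bound.

If the upper bound fails, there is a sequence of codes $A_0$, each avoiding an even distance $d$, with $n\to\infty$, $d/n\to\Delta\ge\sqrt2-1$ and $\liminf\frac1n\log|A_0|>H(\Delta/2)$. In particular $\Delta<1$. Fix $0<\delta<(1-\Delta)/2$ such that
\[
\liminf\tfrac1n\log|A_0|>H(1/2-\delta)>H(1/5)>1/2 .
\]
Since $\Delta\ge\sqrt2-1$, we have $\sqrt2\,\delta<(1-\Delta)/\sqrt2\le\Delta$. So we can fix an integer $\ell$ with
\begin{equation}\label{ell}
\sqrt2\,\delta+5/\ell<\Delta<1-2\delta-10/\ell .
\end{equation}

\emph{Step 1: an interval of high entropy.} Write $\pi_A$ for the uniform measure on a set $A$. Split $[n]$ into $\ell$ intervals whose lengths differ by at most one. For each such interval $I$ and each $x\in A_0$, put
\[
a_I(x)=\lceil\log\pi_{A_0}(x_I\mid x_{I^-})\rceil,\qquad b_I(x)=\lceil\log\pi_{A_0}(x_I\mid x_{I^+})\rceil .
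\]
There is $A\subset A_0$ with $|A|\ge|A_0|/(n+1)^{2\ell+1}$ on which these $2\ell$ integers and the Hamming weight are all constant. For large $n$ we have $\log|A|\ge nH(1/2-\delta)$.

By the chain rule, $\sum_I(a_I+b_I)\le2\ell-2\log|A_0|\le2\ell-n$. So we can fix an interval $I$, of length $m$ say, with $a_I+b_I\le3-m$. Let
\begin{align*}
\Gamma&=\{x\in A:\pi_A(x_I\mid x_{I^-})\le(n+1)^{2\ell+2}e^{a_I}\},\\
\Gamma'&=\{x\in A:\pi_A(x_I\mid x_{I^+})\le(n+1)^{2\ell+2}e^{b_I}\}.
\end{align*}
We have $\pi_A\le(n+1)^{2\ell+1}\pi_{A_0}$. Also, the prefixes with $\pi_A(x_{I^-})<\pi_{A_0}(x_{I^-})/(n+1)$ have total $\pi_A$-mass at most $1/(n+1)$. Hence $\pi_A(\Gamma)=1-o(1)$, and likewise $\pi_A(\Gamma')=1-o(1)$.

\emph{Step 2: a forward and a backward sample.} Let $Z,G,G'$ be independent standard Gaussian vectors in $\R^n$. Set $\kappa_i=0$ for $i\in I$, and $\kappa_i=\kappa$ otherwise. Define
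\[
U_i^0=\Nm(Z_i),\qquad U_i=\Nm\Big(\kappa_iZ_i+\sqrt{1-\kappa_i^2}\,G_i\Big),\qquad U_i'=\Nm\Big(\kappa_iZ_i+\sqrt{1-\kappa_i^2}\,G_i'\Big).
\]
All of these are uniform on $[0,1]$. Choose $\kappa=\kappa(\ell)<1$ so close to $1$ that, for $i\notin I$ and every $p\in[0,1]$, the events $U_i<p$ and $U_i^0<p$ differ with probability at most $1/\ell$.

Define $X$ from left to right, and $Y$ from right to left, by
\begin{align*}
X_i&=\mathbf 1[U_i<p_i],&p_i&=\pi_A(x_i=1\mid x_j=X_j\text{ for all }j<i),\\
Y_i&=\mathbf 1[U_i'<q_i],&q_i&=\pi_A(x_i=1\mid x_j=Y_j\text{ for all }j>i).
\end{align*}
Each of $X,Y$ is uniform on $A$. Given $Z=z$ they are independent; call their conditional laws $\mu_z$ and $\nu_z$. Since $\kappa<1$, these laws are Lipschitz in $z$ in total variation, with a constant depending only on $\ell$. Since $\kappa_i=0$ on $I$,
\begin{equation}\label{free}
\mu_z(x_I\mid x_{I^-})=\pi_A(x_I\mid x_{I^-}),\qquad\nu_z(y_I\mid y_{I^+})=\pi_A(y_I\mid y_{I^+}).
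\end{equation}

We need two distance estimates. The function
\[
x\mapsto H(1/2-\sqrt x)=\log2-\sum_{j\ge1}\frac{(4x)^j}{2j(2j-1)}
\]
is concave and decreasing, and $\sum_i\E H(p_i)=\log|A|$. Therefore $\sum_i\E(p_i-1/2)^2\le\delta^2n$, and likewise for the $q_i$.

Now $p_i$ depends only on Gaussian variables of index less than $i$, and $q_i$ only on those of index greater than $i$. So $p_i$, $q_i$ and $(Z_i,G_i,G_i')$ are independent. Also $\E p_i=\E q_i$. Thus $\sum_i\E(p_i-q_i)^2=\sum_i(\Var p_i+\Var q_i)\le2\delta^2n$. By Cauchy--Schwarz and \eqref{ell}, for large $n$,
\begin{equation}\label{near}
\E\,d_H(X,Y)\le\sum_i\E|p_i-q_i|+\frac{2n}\ell+m\le\sqrt2\,\delta n+\frac{2n}\ell+m\le d-\frac n\ell .
\end{equation}

For the second estimate, define $w(z)\in\{0,1\}^n$ by $w(z)_i=\mathbf 1[z_i<0]$. The variables $-\log\pi_A(X_i\mid X_{<i})$ sum to $\log|A|$. Given the past, they have means $H(p_i)$ and bounded variances. By Chebyshev's inequality, $\sum_iH(p_i)=\log|A|+o(n)$ with probability $1-o(1)$. In that case concavity of $H$ gives $\sum_i|p_i-1/2|\le(\delta+o(1))n$.

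For $i\notin I$, given all Gaussian variables of smaller index, the probability that $X_i\ne w(Z)_i$ is at most $|p_i-1/2|+1/\ell$. Apply Chebyshev's inequality to the corresponding martingale, and argue in the reverse order for $Y$. We find that, with probability $1-o(1)$,
\begin{equation}\label{track}
d_H(X,w(Z)),\ d_H(Y,w(Z))\le(\delta+3/\ell)n .
\end{equation}

\emph{Step 3: pinning.} Take $\gamma$ from Theorem~\ref{exact} with $C=1$ and $c=1/(1600\ell)$. Put $\eps=\min\{\gamma^2,1/(16\ell)\}$. Encode a word $x$ by the unit vector $\hat x=(2x-\mathbf 1)/\sqrt n$, and call a measure \emph{pure} if the covariance of $\hat x$ has norm at most $\eps$.

Apply Lemma~\ref{pin} to $\hat X$ with side information $(Z,\mathbf 1_\Gamma(X))$, and refine the resulting partition by $\Gamma$. Do the same for $\hat Y$ and $\Gamma'$. We obtain partitions $\cP,\cP'$ of $A$, each with at most $k=k(\ell)$ parts.

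Consider the following conditions on a triple $(z,P,P')$. Write $\tilde\mu_z=\mu_z(\cdot\mid P)$ and $\tilde\nu_z=\nu_z(\cdot\mid P')$.
\begin{itemize}
\item[(a)] The mean of $d_H(x,y)$ under $\tilde\mu_z\times\tilde\nu_z$ is less than $d$.
\item[(b)] Both $\tilde\mu_z$ and $\tilde\nu_z$ are pure, and $\mu_z(P),\nu_z(P')\ge1/(16\ell k)$.
\item[(c)] $P\subset\Gamma$ and $P'\subset\Gamma'$.
\item[(d)] Under each of $\tilde\mu_z$ and $\tilde\nu_z$, the mean distance to $w(z)$ is at most $(\delta+4/\ell)n$.
\end{itemize}
Given $(Z,\cP(X),\cP'(Y))=(z,P,P')$, the pair $(X,Y)$ has law $\tilde\mu_z\times\tilde\nu_z$. For this random triple, (a) holds with probability at least $1/\ell$, by \eqref{near} and Markov's inequality. Condition (b) fails with probability at most $1/(4\ell)$. Conditions (c) and (d) fail with probability $o(1)$, by Step 1 and \eqref{track}.

We can therefore fix $P,P'$ such that the Borel set $\Omega$ of all $z$ satisfying (a)--(d) has
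\begin{equation}\label{big}
\P(Z\in\Omega)\ge1/(2\ell k^2).
\end{equation}

\emph{Step 4: the gap.} For $z,z'\in\Omega$, let $Q(z,z')$ be the mean of $d_H$ under $\tilde\mu_z\times\tilde\nu_{z'}$. By \eqref{free}, (b) and (c), this pair of measures satisfies the hypotheses of Lemma~\ref{cubesmooth} with $\mu^0=\mu_z$, $\nu^0=\nu_{z'}$ and
\[
M_1M_2=(16\ell k)^2(n+1)^{4\ell+4}\,4^me^{a_I+b_I}\le n^{O(1)}(4/e)^m\le e^{2m/5}.
\]
The last inequality holds for large $n$ because $\log(4/e)<0.39$. So the pair is $c$-smooth on $[-\pi,\pi]$.

All words of $A$ have the same weight and $d$ is even. Hence there is an integer $t$ with $d_H(x,y)-d=2(t-\ip xy)$ on $A\times A$. Since $A$ avoids the distance $d$, Theorem~\ref{exact} shows that $|d_H-d|$ has mean greater than $2\gamma n$. On the other hand $d_H(x,y)=n(1-\ip{\hat x}{\hat y})/2$, so by \eqref{conc} the standard deviation of $d_H$ is at most $\gamma n$. Thus
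\[
|Q(z,z')-d|>\gamma n\qquad(z,z'\in\Omega).
\]

\emph{Step 5: components.} By \eqref{tv} and the Lipschitz property, there is $\rho=\rho(\ell)>0$ such that moving $z'$ to another point of $\Omega$ within distance $2\rho$ changes $Q(z,z')$ by at most $\gamma n$. By (a), $Q(z,z)<d$. Hence $Q(z,z')<d$ whenever $z,z'$ lie in the same $\rho$-component of $\Omega$. For such $z,z'$, the triangle inequality, (d) and \eqref{ell} give
\[
d_H(w(z),w(z'))\le d+2(\delta+4/\ell)n\le(1-1/\ell)n .
\]
The word $w(Z)$ is uniform on $\{0,1\}^n$. So by (T5), every component has Gaussian measure $o(1)$, uniformly.

Now $\Nm(x+\rho)/\Nm(x)\to\infty$ as $x\to-\infty$. By (T4), the measure of each component is at most $o(1)$ times that of its $\rho$-neighbourhood. These neighbourhoods are disjoint, so $\P(Z\in\Omega)=o(1)$. This contradicts \eqref{big}.
\end{proof}

\section{The Mubayi--R\"odl conjecture: proof of Theorem~\ref{MRthm}}

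The sets of size less than $t$ avoid the intersection size $t$, and so do the sets of size greater than $(n+t)/2$. These two families give the lower bound.

For the upper bound, losing a factor $n+1$, we may consider a family $\mathcal A$ of sets of a single size $k$. It suffices to treat sequences with $t/n\to\tau$ and $k/n\to\kappa$. Put $\beta=\max\{\tau,(1-\tau)/2\}\in[1/3,1/2]$. We must show that $\log|\mathcal A|\le nH(\beta)+o(n)$.

This is trivial unless $\beta<\kappa<1-\beta$, which we now assume. Put $j=k-t$ and $\lambda=\kappa-\tau$. Then
\[
0<\kappa-\beta\le\lambda<1-\beta-\tau\le\beta .
\]
As a binary code, $\mathcal A$ avoids the distance $2j$.

If $\lambda\ge2/9$, then $2\lambda>\sqrt2-1$. Theorem~\ref{codes} gives $\log|\mathcal A|\le nH(\lambda)+o(n)$, which suffices.

Now let $\lambda<2/9$, and put $m=2\lfloor9j/4\rfloor$, so $m\le n$ for large $n$. We have $j/m\to2/9$ and $H(2/9)<0.53<\frac79\log2$. By Theorem~\ref{codes}, every $m$-dimensional subcube contains at most $2^{m-j}e^{o(n)}$ members of $\mathcal A$.

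If $\lambda\ge1/9$, partition the cube into such subcubes. This gives $|\mathcal A|\le2^{n-j}e^{o(n)}\le2^{8n/9}e^{o(n)}$, which suffices because $\frac89\log2<0.62<H(1/3)\le H(\beta)$.

Finally let $\lambda<1/9$. Then $m/2<n/4<\min\{k,n-k\}$ for large $n$. Choose a random $m$-set $J$, a random $(k-m/2)$-subset of $[n]\setminus J$, and a random $m/2$-subset of $J$. The union of the last two sets is a uniform $k$-set. Conditioning on the first two choices gives
\[
\frac{|\mathcal A|}{\binom nk}\le\frac{2^{m-j}e^{o(n)}}{\binom m{m/2}}=2^{-j}e^{o(n)} .
\]
So $\frac1n\log|\mathcal A|\le H(\kappa)-\lambda\log2+o(1)$. Since $H'\le\log2$ on $[1/3,1)$ and $\kappa-\beta\le\lambda$, this is at most $H(\beta)+o(1)$. \qed

\medskip
\noindent\textbf{What remains open.} The growth rate of $\chi(\R^n)$ now lies between $1+\sqrt2$ and $3\sqrt3/2$, and we do not determine it. Our $o(\cdot)$ terms are not explicit, and the exact value of $\ex(n,t)$ for linear $t$ remains unknown.

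\begin{thebibliography}{99}\small
\bibitem{BPT} C. Bachoc, A. Passuello and A. Thiery, The density of sets avoiding distance 1 in Euclidean space, \emph{Discrete Comput. Geom.} 53 (2015).
\bibitem{Be} W. Beckner, Inequalities in Fourier analysis, \emph{Ann. of Math.} 102 (1975).
\bibitem{Bl} H. F. Blichfeldt, The minimum value of quadratic forms, and the closest packing of spheres, \emph{Math. Ann.} 101 (1929).
\bibitem{Dav} J. Davies, Measurable obstructions for unmeasurable colourings, arXiv:2610.12301.
\bibitem{Dav2} J. Davies, Colouring Euclidean spaces, arXiv:2612.00608.
\bibitem{Fr} P. Frankl, Orthogonal vectors in the $n$-dimensional cube and codes with missing distances, \emph{Combinatorica} 6 (1986).
\bibitem{FF} P. Frankl and Z. F\"uredi, On hypergraphs without two edges intersecting in a given number of vertices, \emph{J. Combin. Theory Ser. A} 36 (1984).
\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, \emph{Trans. Amer. Math. Soc.} 300 (1987).
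\bibitem{FW} P. Frankl and R. M. Wilson, Intersection theorems with geometric consequences, \emph{Combinatorica} 1 (1981).
\bibitem{JY} J. Jiang and C. Yang, Binary codes with a forbidden distance, arXiv:2611.04523.
\bibitem{KL} P. Keevash and E. Long, Frankl--R\"odl type theorems for codes and permutations, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{Kl} D. J. Kleitman, On a combinatorial conjecture of Erd\H os, \emph{J. Combin. Theory} 1 (1966).
\bibitem{KZ} A. Kupavskii and D. Zakharov, Spread approximations for forbidden intersections problems, arXiv:2203.13379.
\bibitem{LR} D. G. Larman and C. A. Rogers, The realization of distances within sets in Euclidean space, \emph{Mathematika} 19 (1972).
\bibitem{Ma} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986).
\bibitem{Mo} A. Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008).
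\bibitem{MR} D. Mubayi and V. R\"odl, Specified intersections, \emph{Trans. Amer. Math. Soc.} 366 (2014); arXiv:1107.5651.
\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA} (2012).
\bibitem{Rai} A. M. Raigorodskii, On the chromatic number of a space, \emph{Russian Math. Surveys} 55 (2000).
\bibitem{RY} A. Rao and A. Yehudayoff, Anti-concentration and the exact gap-Hamming problem, arXiv:2201.01374.
\end{thebibliography}

\end{document}
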